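# Classification and uniqueness of blow-ups in the vectorial obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all blow-ups of the system $\Delta u-\partial_tu=\frac{u}{|u|}\chi_{\{|u|>0\}}$, in every dimension and for any number of components. They are half-space solutions, two-phase solutions, polynomials, or vortices $\frac1{k+1}|x'|x'$ with $x'\in\mathbb R^k$. We prove that the blow-up is unique at every free boundary point where the gradient vanishes, and we stratify the singular set. We also prove that $D^2u$ and $\partial_tu$ are locally bounded.

## 1. Introduction

Let $f(z)=z/|z|$ for $z\in\mathbb R^m\setminus\{0\}$, and $f(0)=0$. We study locally bounded distributional solutions of
$$\Delta u-\partial_tu=f(u),\qquad u(x,t)\in\mathbb R^m,\quad x\in\mathbb R^n. \tag{1}$$
We take $n\ge1$ and $m\ge2$; scalar solutions are included by adding a zero component. Stationary solutions are the local minimizers of $\int|\nabla u|^2+2|u|$.

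Solutions lie in $W^{2,1}_{p,\rm loc}$ for all $p<\infty$. Let $\Gamma=\partial\{|u|>0\}$. Where $\nabla u\ne0$ the implicit function theorem applies, so the set of interest is $\Gamma_0=\Gamma\cap\{\nabla u=0\}$. For $X=(x_0,t_0)$ put
$$u_{X,r}(x,t)=r^{-2}u(x_0+rx,t_0+r^2t),\qquad Q_r^-(X)=B_r(x_0)\times(t_0-r^2,t_0],$$
and let $Q_r=B_r\times(-r^2,r^2)$. A *blow-up* at $X\in\Gamma_0$ is a limit of $u_{X,r_j}$ with $r_j\to0$.

### Previous results

- Andersson, Shahgholian, Uraltseva and Weiss [ASUW] introduced the elliptic system. They proved quadratic growth, and $C^{1,\alpha}$ regularity of $\Gamma$ near *regular points*, where some blow-up is a half-space solution. Fotouhi and Koch [FK] proved higher regularity there.
- Aleksanyan, Fotouhi, Shahgholian and Weiss [AFSW] treated the parabolic system with right-hand side $|u|^{q-1}u$, $0\le q<1$. They proved optimal growth, and that near regular points $\Gamma$ is $C^{1,\alpha}$ in space and $C^{0,1/2}$ in time.
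- Du, Tang and Wang [DTW] recently proved that stationary solutions are $C^{1,1}$, answering a question in [ASUW].

For scalar solutions the remaining points are understood: see [C, M, CPS, LM] for one phase and [SW, SUW1, SUW2] for two phases. That theory uses convexity, comparison, or the Alt–Caffarelli–Friedman formula, which are not available for the system. For $m\ge2$, to my knowledge, there was no classification of blow-ups and no uniqueness or structure theorem at non-regular points, even in the elliptic case.

### New results

Below, $\nu\in\mathbb R^n$ and $e,e_\pm\in\mathbb R^m$ are unit vectors.

**Theorem 1 (classification).** *Let $u\not\equiv0$ solve (1) in $\mathbb R^n\times(-\infty,0)$, with polynomial growth in $x$ and $u(\lambda x,\lambda^2t)=\lambda^2u(x,t)$ for all $\lambda>0$. Then $u$ is one of the following.*

- (H) $\ \frac12(x\cdot\nu)_+^2\,e$.
- (T) $\ \frac12(x\cdot\nu)_+^2\,e_++\frac12(x\cdot\nu)_-^2\,e_-$.
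- (P) $\ (\frac12x\cdot Ax-bt)\,e$, *where $A=A^T\ge0$, $b\ge0$ and $\operatorname{tr}A+b=1$.*
- (V$_k$) $\ \frac1{k+1}|Ex|\,Ex$, *where $E:\mathbb R^n\to\mathbb R^m$ is a partial isometry of rank $k\ge2$.*

All of these are solutions. We allow $e_+=e_-$, so (T) and (P) overlap. Taking $b=0$ gives the complete list of nonzero 2-homogeneous solutions of $\Delta u=f(u)$.

**Theorem 2 (uniqueness and structure).** *Let $u$ solve (1) in an open set.*

(a) *At every $X\in\Gamma_0$, the rescalings $u_{X,r}$ converge as $r\to0$, locally uniformly on $\{t\le0\}$, to a solution $u_X$ from Theorem 1.*

*Let $\rm Reg$ be the set of points of type* (H), *$\Sigma_1$ the set of type* (T) *or* (P), *and $\Sigma_k$ the set of type* (V$_k$) *for $k\ge2$.*

(b) *A point $X\in\Gamma$ lies in $\rm Reg$ if and only if*
$$\limsup_{r\to0}\frac{|\{u=0\}\cap Q_r^-(X)|}{|Q_r^-|}>0 .$$

(c) *Each set $\bigcup_{l\ge k}\Sigma_l$ is relatively closed. For $X=(x_0,t_0)\in\Sigma_k$ and $t\le0$,*
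$$|u(x_0+x,t_0+t)|=\tfrac12x\cdot A_Xx-b_Xt+o(|x|^2+|t|).$$
*The coefficients are continuous on $\Sigma_k$, and the error is locally uniform on $\Sigma_k$.*

(d) *Near $X\in\Sigma_k$, the slice $\Sigma_k\cap\{t=t_0\}$ lies in a $C^1$ submanifold of $\mathbb R^n$ of codimension $\operatorname{rank}A_X$. This rank is $k$ when $k\ge2$. The parabolic Hausdorff dimension of $\Sigma_k$ is at most $n+2-k$.*

The solutions in Theorem 1 show that these dimensions are sharp. For stationary solutions, Theorem 2 is the vectorial counterpart of Caffarelli's dichotomy and of his theorem on the singular set [C]. Together with [ASUW], it shows that the whole elliptic free boundary is covered by countably many $C^1$ hypersurfaces.

**Theorem 3 (optimal regularity).** *If $u$ is a bounded solution in $Q_1$, then $|D^2u|+|\partial_tu|\le C(n,m,\|u\|_\infty)$ a.e. in $Q_{1/2}$.*

The exponents $0<q<1$ of [AFSW] are not treated here.

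### Methods and credit

Theorem 1 rests on a maximality principle: in its essential variables, a truly vectorial self-similar solution has the largest Weiss energy among all self-similar solutions. Comparing it with the vortex in both directions identifies it.

Uniqueness is delicate because the singular blow-ups are in general degenerate. At vortices we prove a Łojasiewicz inequality (compare [S, CSV]). At polynomials we prove a substitute for Monneau's formula [M]. At two-phase points we show that an approximate mirror symmetry improves from scale to scale. Reflections were used differently in [SW], and improvement of symmetry is an idea familiar from [BC].

Theorem 3 uses the projection method of [ALS]. Its proof is a Gaussian version of the two-regime argument of [DTW].

## 2. Notation

Unless stated otherwise, integrals, $\langle\cdot,\cdot\rangle$, $\|\cdot\|$, $L^2$ and $H^1$ refer to the standard Gaussian probability measure $\gamma$. The embedding $H^1\subset L^2$ is compact.

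Let $L=\Delta-y\cdot\nabla$. Let $\mathcal H_j=\ker(L+j)$ be the space of scalar or vector Hermite polynomials of degree $j$, with orthogonal projection $\Pi_j$. Put $\Pi_{\le1}=\Pi_0+\Pi_1$ and
$$\mathcal Q(w)=\int\big(|\nabla w|^2-2|w|^2\big)=\sum_j(j-2)\|\Pi_jw\|^2,\qquad W(w)=\mathcal Q(w)+2\int|w| .$$
Quadratic forms and their bilinear forms are denoted by the same letter.

A *profile* is a map $Z\in H^1$ satisfying
$$(L+2)Z=f(Z). \tag{2}$$
Profiles lie in $H^2\cap W^{2,p}_{\rm loc}\cap C^1$. If $u$ is as in Theorem 1, then $Z=u(\cdot,-\frac12)$ is a profile, and it determines $u$. We write
$$\rho=|Z|,\qquad \omega=f(Z),\qquad \Omega=\{Z\ne0\}.$$
Testing (2) gives $W(Z)=\int\rho$ and, for every $\Phi\in H^1$,
$$W(\Phi)-W(Z)=\mathcal Q(\Phi-Z)+2\int\big(|\Phi|-f(Z)\cdot\Phi\big). \tag{3}$$
Thus $W=\frac14$ for (H), $W=\frac12$ for (T) and (P), and $W=\frac k{k+1}$ for (V$_k$).

We also use
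$$\beta(z,\tilde z):=(f(z)-f(\tilde z))\cdot(z-\tilde z)=(|z|+|\tilde z|)\big(1-f(z)\cdot f(\tilde z)\big)\ge\tfrac12(|z|+|\tilde z|)|f(z)-f(\tilde z)|^2. \tag{4}$$

## 3. Proof of Theorem 1

Let $Z\ne0$ be a profile and let $G=\int\nabla Z$, so that $\Pi_1Z=Gy$.

**Lemma 3.1.** *Either $Z$ is of type* (P), *or $Z$ is invariant under translations along $\ker G$.*

*Proof.* Suppose the first coordinate direction lies in $\ker G$. Put $v=\partial_1Z$ and $\partial_1^*=y_1-\partial_1$. The maps $f_\delta(z)=z/\sqrt{|z|^2+\delta^2}$ satisfy $Df_\delta\ge0$ and converge boundedly to $f$. Hence
$$0\le\lim_{\delta\to0}\langle\partial_1f_\delta(Z),v\rangle=\langle f(Z),\partial_1^*v\rangle=\sum_j(2-j)\|\partial_1\Pi_jZ\|^2 .$$
Since $\partial_1\Pi_1Z=0$, we get $\partial_1\Pi_jZ=0$ for all $j\ne2$. So $c=\partial_1^2Z$ is a constant vector, and $f(Z)=\sum(2-j)\Pi_jZ$ does not depend on $y_1$.

On almost every line in the $y_1$ direction, $Z$ is therefore a polynomial with second derivative $c$ and values in the ray $[0,\infty)\omega$. If $c=0$, this polynomial is constant, so $v=0$. If $c\neq0$, then $\omega=c/|c|=:e$ almost everywhere. In that case $Z\in e/2+\mathcal H_2$ and $Z=\rho e$, which is type (P). ∎

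**Lemma 3.2 (maximality).** *Suppose that $\operatorname{rank}G=n$ and that $\omega$ is not locally constant in $\Omega$. Then $n\ge2$, and $W(\tilde Z)\le W(Z)$ for every profile $\tilde Z$ on $\mathbb R^n$. If equality holds, then $\tilde Z=MZ+P$, where $P\in\mathcal H_2$ and $M$ is a matrix with $|MZ|=|Z|$.*

*Proof.* Let $\mathcal X_0$ be the span of the components $Z^i$, and let $\mathcal X=\mathcal X_0+\mathbb R\rho$. On $\mathcal X$ consider
$$\mathfrak q(\phi)=\mathcal Q(\phi)+\int_\Omega\frac{\phi^2}\rho .$$
By (2), $\mathfrak q(\mathcal X_0,\mathcal X)=0$. Moreover
$$\mathfrak q(\rho)=\mathfrak q(\rho)-\sum_i\mathfrak q(Z^i)=-\int_\Omega\rho^2|\nabla\omega|^2<0 .$$
So $\mathfrak q\le0$ on $\mathcal X$, with equality exactly on $\mathcal X_0$.

If $0\ne\phi\in\mathcal X$ and $\Pi_{\le1}\phi=0$, then $\mathfrak q(\phi)>0$, which is impossible. Thus $\Pi_{\le1}$ is injective on $\mathcal X$. Also $\dim\mathcal X_0\ge\operatorname{rank}G=n$. Hence $\dim\mathcal X_0=n$, and
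$$\Pi_{\le1}\text{ maps }\mathcal X\text{ onto the affine functions.} \tag{5}$$
If $n=1$, then $Z$ takes values in a line and $\omega$ is locally constant. So $n\ge2$.

Choose $\Phi\in\mathcal X^m$ with $\Pi_{\le1}\Phi=\Pi_{\le1}\tilde Z$. Then $\mathcal Q(\Phi-\tilde Z)\ge0$, and (3) for $\tilde Z$ gives
$$W(\tilde Z)\le W(\Phi)=\sum_i\mathfrak q(\Phi^i)-\int_\Omega\frac{(|\Phi|-\rho)^2}{\rho}+\int\rho\le W(Z).$$
Equality forces $\Phi\in\mathcal X_0^m$, $|\Phi|=\rho$ and $\Phi-\tilde Z\in\mathcal H_2$. ∎

We will twice use the following fact. Let $k\ge2$ and let $E:\mathbb R^k\to\mathbb R^m$ be a linear isometry. Then
$$P\in\mathcal H_2\ \text{ and }\ P(y)\parallel Ey\ \text{ on }\mathbb R^k\quad\Longrightarrow\quad P=0. \tag{6}$$
Indeed, divisibility gives $P=(a\cdot y+c)Ey$. Then $\Pi_0P=Ea$ and $\Pi_1P=cEy$, and both must vanish.

### Case 1: $\omega$ is not locally constant

By Lemma 3.1, we may regard $Z$ as a profile on $(\ker G)^\perp=\mathbb R^k$, where $k=\operatorname{rank}G\le m$. There it satisfies the hypotheses of Lemma 3.2, so $k\ge2$.

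The vortex $Z_*=\frac1{k+1}|y|(y,0)$ on $\mathbb R^k$ satisfies the same hypotheses. Applying the lemma in both directions gives $W(Z)=W(Z_*)$. Its equality case gives
$$Z=\tfrac1{k+1}|y|Ey+P$$
with $E$ an isometry and $P\in\mathcal H_2$. Then $f(Z)=(L+2)Z=Ey/|y|$, so $P\parallel Ey$. By (6), $P=0$. This is type (V$_k$).

### Case 2: $\omega$ is locally constant

Let $O$ be a component of $\{|Z|+|\nabla Z|>0\}$. Both $Z$ and $\nabla Z$ are continuous Sobolev functions vanishing on $\partial O$. Hence $Z\chi_O$ is again a profile.

This profile takes values in a line. To see this, consider a point where $Z=0$ and some component $\phi$ of $Z$ has nonzero gradient. Locally $\omega$ is constant on each side of $\{\phi=0\}$, so $Z=\phi\,c_\pm$ there. Since $Z\in C^1$, we have $c_+=c_-$. Thus the line containing the values of $Z$ is locally constant in $O$.

By Lemma 3.1, $Z\chi_O$ is of type (P) or depends on one variable. In the second case it equals $z(y)e$, where
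$$z''-yz'+2z=\operatorname{sgn}z\quad\text{on }\mathbb R$$
and $\{|z|+|z'|>0\}$ is an interval. Call the components of $\{z\ne0\}$ *nodal intervals*. They have three properties.

1. There are at most two. Indeed, $\mathcal Q(z\chi_I)=-\int_I|z|<0$ for each nodal interval $I$, and $\mathcal Q$ has index two on $\mathbb R$.
2. On an unbounded one, $z=\pm\frac12+c(y^2-1)$. The other homogeneous solution grows like $|y|^{-3}e^{y^2/2}$ and is not in $L^2$.
3. If $z'=0$ at an endpoint of a bounded one, then $0$ lies strictly between that endpoint and any interior critical point. This is Sturm's separation theorem, since $z'$ and $y$ both solve $v''-yv'+v=0$.

Suppose there is one nodal interval. Then $z'=0$ at its finite endpoints, so it is unbounded by property 3. Property 2 now gives type (H) or (P).

Suppose there are two. They are adjacent, say $(a,b)$ and $(b,d)$, with $z'(b)\ne0$ and with $z'=0$ at any finite outer endpoint. After a reflection, $b\ge0$. Property 3 gives $d=\infty$ and $-\infty\le a<0$. Property 2 then gives $b>0$. But (2) implies $\int(y^2-1)\operatorname{sgn}z=0$, that is,
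$$2be^{-b^2/2}=ae^{-a^2/2}\le0,$$
where the right side is $0$ if $a=-\infty$. This is a contradiction.

So every $Z\chi_O$ is of type (H) or (P). The sets $O$ are disjoint. Hence there is only one of them, or there are two opposite half-spaces, which is type (T). ∎

## 4. Optimal regularity and the energy

Let $u$ be a bounded solution in $Q_1$. Fix $\zeta\in C_c^\infty(B_{7/8})$ with $\zeta=1$ on $B_{3/4}$. For $X=(x_0,t_0)\in Q_{1/2}$, $s\ge0$ and $r=e^{-s}$, put
$$U(y,s)=U_X(y,s)=r^{-2}(\zeta u)(x_0+ry,\,t_0-r^2/2).$$
Then, with constants independent of $X$,
$$\partial_sU=(L+2)U-f(U)+h,\qquad |h|\le C\chi_{\{|y|\ge e^s/4\}},\qquad\|h(s)\|\le Ce^{-2s}. \tag{7}$$

### Proof of Theorem 3

Let $a=u(X)$, $G=\nabla u(X)$, $\ell_s(y)=e^{2s}a+e^sGy$ and $P=\Pi_2U$. The forcing $h-f(U)$ is bounded.

Integrate the modes $j\ge3$ of (7) forward from $s=0$. Integrate the modes $j=0,1$ backward from $s=\infty$, using $e^{-2s}\Pi_0U\to a$ and $e^{-s}\Pi_1U\to Gy$. This gives
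$$\|U-\ell_s-P\|\le C,\qquad P'=\Pi_2h-\Pi_2f(U). \tag{8}$$
We show that $\|P\|\le C$. Let $s_1=\inf\{s\ge0:\|\ell_s\|\ge1\}\in[0,\infty]$.

*Before $s_1$.* Here $\|U-P\|\le C$. Pointwise, $P\cdot f(U)\ge|P|-2|U-P|$. All norms on $\mathcal H_2$ are equivalent, so $\langle P,f(U)\rangle\ge0$ once $\|P\|$ exceeds a fixed constant. At such times $\|P\|'\le\|h\|$. Hence $\|P\|\le C$ up to $s_1$.

*After $s_1$.* A nonzero affine map $\ell$ satisfies $\gamma(|\ell|\le\varepsilon\|\ell\|)\le C\varepsilon$. Also $|f(\Phi)-f(\ell)|\le2|\Phi-\ell|/|\ell|$. Optimizing in $\varepsilon$ gives
$$\|f(\Phi)-f(\ell)\|\le C\big(\|\Phi-\ell\|/\|\ell\|\big)^{1/3}. \tag{9}$$
At $s=s_1+\tau$ we have $\|\ell_s\|\ge e^\tau$, and $\|U-\ell_s\|\le C(1+\tau)$ by (8). Therefore $\int_{s_1}^\infty\|f(U)-f(\ell_s)\|\,ds\le C$.

Next, $\Pi_2f(a)=0$, and $\Pi_2f(Gy)=0$ by oddness. So $\Pi_2f(\ell_s)=0$ if $a=0$ or $G=0$. Otherwise (9) gives
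$$\|\Pi_2f(\ell_s)\|\le C\min(\lambda,\lambda^{-1})^{1/3},\qquad\lambda=e^s|a|/|G|.$$
The integral of this in $s$ is bounded independently of $a$ and $G$. Thus $\int_{s_1}^\infty\|P'\|\,ds\le C$.

Finally, $D^2P=\int D^2(\zeta u)(x_0+ry,t_0-r^2/2)\,d\gamma(y)$. As a function of $X$, this converges to $D^2u$ in distributions as $r\to0$. So $D^2u$ is bounded, and (1) then bounds $\partial_tu$. ∎

### The energy

Theorem 2 is local, so from now on $X\in\Gamma_0\cap Q_{1/2}$. By Theorem 3 and interpolation, $u$ is locally Lipschitz in time and $\nabla u$ is locally $\frac12$-Hölder in time. Hence every $U_X(s)$ lies in
$$\mathcal K=\{U:\ |U(0)|+|\nabla U(0)|+\|D^2U\|_\infty\le C_0\}$$
for a fixed $C_0$, which we take large enough that $\mathcal K$ contains all profiles. The set $\mathcal K$ is compact in $L^2$, in $H^1$ and in $C^1_{\rm loc}$, and these topologies agree on it.

Put $g(U)=f(U)-(L+2)U$, so that $\partial_sU=-g+h$. Since $\partial_s|U|=f(U)\cdot\partial_sU$ a.e., we have
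$$\tfrac d{ds}W(U)=2\langle g,\partial_sU\rangle\le-\|g\|^2+\|h\|^2 .$$
This is Weiss's monotonicity formula [W, AFSW]. Define
$$\mathcal E_X(s)=W(U_X(s))+e^{-s},\qquad\eta^2=\|g\|^2+\tfrac12e^{-s}.$$
For large $s$, uniformly in $X$,
$$\mathcal E_X'\le-\eta^2,\qquad\|\partial_sU\|\le C\eta,\qquad\|h\|\le C\eta^2. \tag{10}$$
The limit $\Theta(X)=\lim_{s\to\infty}\mathcal E_X(s)$ exists and is upper semicontinuous on $\Gamma_0$.

We also need the nondegeneracy estimate of [AFSW, §2.2]:
$$\sup_{Q_r^-(Y)}|u|\ge c_nr^2\qquad\text{if }Y\in\overline{\{|u|>0\}}\text{ and }Q_r^-(Y)\subset Q_1. \tag{11}$$

**Lemma 4.1.** *Let $K\subset\Gamma_0\cap Q_{1/2}$ be compact, with $\Theta$ constant on $K$.*

(i) *Uniformly on $K$, as $s\to\infty$, we have $\mathcal E_X(s)\to\Theta$ and $\sup_{|\tau|\le T}\|U_X(s+\tau)-U_X(s)\|\to0$ for each $T$.*

(ii) *Suppose $X_j\in K$, $s_j\to\infty$ and $U_{X_j}(s_j)\to Z$. Then $Z$ is a nonzero profile with $W(Z)=\Theta$. The maps $u_{X_j,e^{-s_j}}$ converge locally uniformly on $\{t\le0\}$ to the corresponding self-similar solution.*

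*Proof.* Part (i) follows from Dini's theorem and (10).

For (ii), by (10) we may shift $s_j$ by at most $1$ so that $\|g\|\to0$, and by (i) this does not change the limit. Then $Z\in H^2$, and (2) holds on $\{Z\ne0\}$. Both sides of (2) vanish a.e. on $\{Z=0\}$, so $Z$ is a profile. Convergence in $H^1$ gives $W(Z)=\Theta$.

The rescalings converge for $t<0$ by (i), and up to $t=0$ by Theorem 3. By (11), $Z\ne0$. ∎

In particular, $\Theta$ takes values in the finite set $\{\frac14\}\cup\{\frac k{k+1}:1\le k\le\min(n,m)\}$.

In Sections 5–7 we use the following setting.

> **(S)** $K$ is as in Lemma 4.1, $X_j\in K$ and $U_j=U_{X_j}$. Moreover $s_j\to\infty$, $s_j\le s_j'$, $U_j(s_j)\to Z$ and $U_j(s_j')\to Z'$.

## 5. Half-spaces, vortices and polynomials

Let (P\*) denote the profiles of type (P) that are not of type (T). Their zero set is empty or is a subspace of codimension at least two.

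In this section $Z$ is of type (H), (V$_k$) or (P\*). After rotations, we attach to $Z$ an orbit $\mathcal O$ and a space $\mathcal N\subset\mathcal H_2$ as follows. For vortices we write $y=(y',y'')\in\mathbb R^k\times\mathbb R^{n-k}$.

| Type | $Z$ | $\mathcal O$ is the orbit under | $\mathcal N$ |
|---|---|---|---|
| (H) | $\frac12(y_1)_+^2e$ | $O(n)\times O(m)$ | $\{0\}$ |
| (V$_k$) | $\frac1{k+1}\lvert y'\rvert(y',0)$ | $O(n)\times O(m)$ | $\{(a\cdot y'')(y',0)\}$ |
| (P\*) | $\rho e$ | $O(m)$ | $\{pe:\ p\in\mathcal H_2\text{ scalar}\}$ |

The tangent space $T_Z\mathcal O$ is spanned by the fields $MZ$ with $M$ skew, together with $y_l\partial_1Z$ $(l>1)$ in case (H) and $y_l\partial_iZ$ $(i\le k<l)$ in case (V$_k$).

Elements of $\mathcal N$ are pointwise parallel to $Z$. Using also parity in $y'$ for vortices, we get $\mathcal N\perp T_Z\mathcal O$.

Write $w^\perp=w-(w\cdot\omega)\omega$. Let $\mathcal D$ be the space of $w\in H^1$ that vanish a.e. outside $\Omega$ and satisfy
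$$J(w):=\mathcal Q(w)+\int_\Omega\frac{|w^\perp|^2}\rho<\infty .$$
Maps with compact support in $\Omega$ are dense in $\mathcal D$. To see this, truncate $|w|$ and multiply by scalar cutoffs, using Hardy's inequality in case (H) and the zero capacity of $\Omega^c$ otherwise.

For $\psi>0$ smooth in $\Omega$ and $\phi$ compactly supported in $\Omega$,
$$\int\Big(|\nabla\phi|^2+\frac{L\psi}\psi\phi^2\Big)=\int\psi^2|\nabla(\phi/\psi)|^2. \tag{12}$$
In cases (H) and (P\*) we have $L\rho=1-2\rho$ in $\Omega$, and $\Omega$ is connected. By density and Fatou's lemma, every scalar $\phi\in H^1$ vanishing outside $\Omega$ then satisfies
$$\mathcal Q(\phi)+\int_\Omega\frac{\phi^2}\rho\ge0,\quad\text{with equality only if }\phi\in\mathbb R\rho. \tag{13}$$

**Lemma 5.1.** *If $w\in\mathcal D$ and $(L+2)w=w^\perp/\rho$ in $\Omega$, then $w\in T_Z\mathcal O\oplus\mathcal N$.*

*Proof.* By density, $J(w,\cdot)=0$ on $\mathcal D$.

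In cases (H) and (P\*), (13) shows that the components orthogonal to $e$ are multiples of $\rho$. In case (P\*), $w\cdot e\in\mathcal H_2$. In case (H), the odd extension of $w\cdot e$ lies in $\mathcal H_2$, so it is a combination of the $y_1y_l$ with $l>1$. This settles both cases.

In case (V$_k$), expand $w=\sum w_\alpha(y')H_\alpha(y'')$ in Hermite polynomials. On $\mathbb R^k$ we have $J(w_\alpha,\cdot)=-|\alpha|\langle w_\alpha,\cdot\rangle$.

*If $|\alpha|\ge2$,* then $\nabla w_\alpha=0$ and $w_\alpha^\perp=0$. So $w_\alpha=0$.

*If $|\alpha|=1$,* a component $\phi$ of $w_\alpha$ normal to $\mathbb R^k\times\{0\}$ satisfies
$$\int\big(|\nabla\phi|^2+(k+1)|y'|^{-2}\phi^2-\phi^2\big)=0 .$$
For $\psi=|y'|$ we have $L\psi/\psi=(k-1)|y'|^{-2}-1$, so (12) gives $\phi=0$.

The fields $\partial_iZ$ solve the same equation as $w_\alpha$, and their means span $\mathbb R^k\times\{0\}$. Subtract a combination of them from $w_\alpha$ to obtain $v$ with mean zero. Then
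$$\int\big(|\nabla v|^2-|v|^2+|v^\perp|^2/\rho\big)=0 .$$
By the Gaussian Poincaré inequality, $v$ is linear and $v^\perp=0$. Hence $v\in\mathbb R(y',0)$.

*If $\alpha=0$,* use (5) to choose $\Phi\in\mathcal X^m$ with $\Pi_{\le1}\Phi=\Pi_{\le1}w_0$. Then
$$0\le J(\Phi-w_0)=J(\Phi)=\sum_i\mathfrak q(\Phi^i)-\int\frac{(\Phi\cdot\omega)^2}\rho\le0 .$$
So $\Phi=MZ$ with $MZ\cdot Z=0$, and $M$ may be taken skew. Also $\Phi-w_0$ lies in $\mathcal H_2$ and is parallel to $Z$. By (6), $w_0=\Phi$. ∎

**Proposition 5.2.** *There are $\delta,C>0$ and $\theta\in(0,1)$ with the following property. Let $U\in\mathcal K$ and $Z\in\mathcal O$ satisfy $d:=\operatorname{dist}(U,\mathcal O)=\|U-Z\|\le\delta$, and put $g=g(U)$. Then*

(i) $\langle g,U-Z\rangle\ge-C\|g\|^2$;

(ii) *in cases* (H) *and* (V$_k$), $\ W(U)-W(Z)\le C\|g\|^{1+\theta}$.

*Proof.* By symmetry we may fix $Z$. Since $U-Z\perp T_Z\mathcal O$, we can write $U-Z=N+w$ with $N\in\mathcal N$ and $w\perp T_Z\mathcal O\oplus\mathcal N$. Put $\mathcal B=\int\beta(U,Z)$. We claim that, for small $\delta$,
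$$4\|w\|^2\le\|\nabla w\|^2+\mathcal B+C\|g\|^2. \tag{14}$$

If not, there are $U_i\to Z$ in $\mathcal K$ with
$$\|\nabla w_i\|^2+\mathcal B_i+i\|g_i\|^2<4\varepsilon_i^2,\qquad\varepsilon_i=\|w_i\|\to0.$$
A subsequence of $w_i/\varepsilon_i$ converges weakly in $H^1$ to some $v\perp T_Z\mathcal O\oplus\mathcal N$ with $\|v\|=1$.

On any compact subset of $\Omega$, the map $Z+N_i$ is a positive multiple of $Z$ for large $i$. On that set,
$$f(U_i)-f(Z)=f(Z+N_i+w_i)-f(Z+N_i)=w_i^\perp/\rho+o(|w_i|).$$
This holds however large $N_i$ is compared with $w_i$. Since $(L+2)w_i=f(U_i)-f(Z)-g_i$, we obtain $(L+2)v=v^\perp/\rho$ in $\Omega$. By (4), $\int_\Omega|v^\perp|^2/\rho\le4$.

In case (H) we also have $\int_{\Omega^c}|w_i|\le\mathcal B_i\le4\varepsilon_i^2$, so $v=0$ outside $\Omega$. Thus $v\in\mathcal D$ in all cases. Lemma 5.1 gives $v=0$, a contradiction. This proves (14).

Now $\langle g,U-Z\rangle=\mathcal Q(U-Z)+\mathcal B=\mathcal Q(w)+\mathcal B$. With (14), this gives
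$$\tfrac12\big(\|\nabla w\|^2+\mathcal B\big)\le\langle g,U-Z\rangle+C\|g\|^2 ,$$
which proves (i). Using also (3) and $|U|-f(Z)\cdot U\le\beta(U,Z)$, we get
$$W(U)-W(Z)\le2\big(\|w\|_{H^1}^2+\mathcal B\big)\le C\big(\|g\|d+\|g\|^2\big). \tag{15}$$
Since $\|g\|$ is bounded on $\mathcal K$, it follows that $\|w\|+\mathcal B\le C\|g\|^{1/2}$. In case (H) we have $d=\|w\|$, and (ii) follows.

In case (V$_k$), write $N=(a\cdot y'')(y',0)$ and suppose $a\neq0$. The set
$$\{a\cdot y''\le-|a|,\ \ |a|/2\le|y'|\le|a|\}$$
has measure at least $c|a|^k$. On it,
$$\tfrac13|a|^2\le-\omega\cdot(Z+N)\le|U|-\omega\cdot U+|w| .$$
Integrating gives $|a|^{k+2}\le C(\mathcal B+\|w\|)\le C\|g\|^{1/2}$. Hence $d\le C\|g\|^{1/(2k+4)}$, and (15) gives (ii). ∎

**Corollary 5.3.** *Assume* (S). *If $Z$ is of type* (H) *or* (V$_k$), *then $Z'=Z$. If $Z$ is of type* (P\*), *then $|Z'|=|Z|$.*

*Proof.* In the first case, $\mathcal O$ consists of all profiles with energy $\Theta$. By Lemma 4.1, $\operatorname{dist}(U_j(s),\mathcal O)\le\delta$ for all $s\ge s_j$ once $j$ is large. Proposition 5.2(ii) gives $\mathcal E-\Theta\le C\eta^{1+\theta}$. By (10),
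$$-\frac d{ds}(\mathcal E-\Theta)^{\theta/(1+\theta)}\ge c\eta\ge c'\|\partial_sU_j\| .$$
So $\int_{s_j}^\infty\|\partial_sU_j\|\,ds\to0$.

In the second case, let $d(s)=\operatorname{dist}(U_j(s),\mathcal O)$. While $d\le\delta$, Proposition 5.2(i) and (10) give $(d^2)'\le C\eta^2$ a.e. Hence
$$d(s)^2\le d(s_j)^2+C\big(\mathcal E_{X_j}(s_j)-\Theta\big).$$
The right side tends to $0$, so for large $j$ the bound persists for all $s\ge s_j$. Thus $Z'\in\mathcal O$. ∎

## 6. Two-phase profiles

Let $\mathcal T$ be the compact set of profiles of type (T). Such a profile determines $(\nu,e_+,e_-)$ up to replacing it by $(-\nu,e_-,e_+)$.

**Proposition 6.1.** *Assume* (S), *and that $\sup_{[s_j,s_j']}\operatorname{dist}(U_j(s),\mathcal T)\to0$. Then the parameters of $Z$ and $Z'$ satisfy $\nu'=\pm\nu$. Moreover, there is a single hyperplane reflection $S$ of $\mathbb R^m$ with $Se_+=e_-$ and $Se_+'=e_-'$.*

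*Proof.* By Lemma 4.1(i), we may move $s_j$ by a bounded amount, or by an amount tending to infinity slowly enough, without changing $Z$. The conclusion is clear if $Z=Z'$. So we may assume that $s_j'-s_j$ is an integer tending to infinity.

Write $U=U_j$. The symbol $o(1)$ refers to $j\to\infty$, uniformly for $s\in[s_j,s_j']$. Choose $Z_s\in\mathcal T$ with $\|U(s)-Z_s\|=o(1)$. Then $\|Z_{s+\tau}-Z_s\|=o(1)$ for $|\tau|\le1$.

### Step 1. All but two components decay

We show that there are $\sigma_1>0$ and two-dimensional subspaces $\Lambda_j\subset\mathbb R^m$ such that
$$\|\operatorname{pr}_{\Lambda_j^\perp}U(s)\|\le Ce^{-\sigma_1(s-s_j)}\quad\text{on }[s_j,s_j']. \tag{16}$$

For a unit vector $\xi$, the function $\phi=\xi\cdot U$ solves
$$\partial_s\phi=(L+2)\phi-\phi/|U|+\xi\cdot h,$$
where quotients by $|U|$ are set to zero on $\{U=0\}$. Let $\pi_s$ be the orthogonal projection onto the span of $(y\cdot\nu)_+^2$ and $(y\cdot\nu)_-^2$, where $\nu$ belongs to $Z_s$. Put
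$$a(s)=\|\pi_s\phi(s)\|,\qquad\kappa(s)=\max\{\|\phi(s)\|,e^{-s}\}.$$
Gronwall's inequality gives $\|\phi\|\le C\kappa(s)$ on $[s,s+1]$. The next two estimates are uniform in $\xi$.

First,
$$a(s+\tau)=a(s)+o(1)\kappa(s)\qquad(0\le\tau\le1). \tag{17}$$
Indeed, $\psi=(y\cdot\nu)_\pm^2$ solves $(L+2-|Z_s|^{-1})\psi=0$ in its half-space. Cut $\psi$ off near the interface and near infinity. The error near the interface is bounded and is supported in a thin slab. So for each $\varepsilon>0$ we obtain $\psi_\varepsilon$, compactly supported in the open half-space, with
$$\|\psi_\varepsilon-\psi\|+\|(L+2-|Z_s|^{-1})\psi_\varepsilon\|\le\varepsilon .$$
On its support, $|U|^{-1}=|Z_s|^{-1}+o(1)$. Testing the equation with $\psi_\varepsilon$, and using $\|\pi_{s+\tau}-\pi_s\|=o(1)$, proves (17).

Second, there is $\sigma\in(0,1)$ such that, for large $j$,
$$\|\phi(s)\|\ge\tfrac43a(s)\quad\Longrightarrow\quad\mathcal Q(\phi)+\int\frac{\phi^2}{|U|}\ge\sigma\|\phi\|^2 . \tag{18}$$
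Otherwise, normalized counterexamples converge weakly in $H^1$ to some $\phi$ with $\|\phi\|=1$, $\|\pi\phi\|\le\frac34$ and $\mathcal Q(\phi)+\int2\phi^2/(y\cdot\nu)^2\le0$. Finiteness of the last integral forces zero trace on the interface. Then (13), applied on each half-space, gives $\phi=\pi\phi$. This is a contradiction.

From (17) and (18),
$$\kappa(s+1)\le\max\{e^{-\sigma}\kappa(s),\tfrac43a(s)\}+o(1)\kappa(s). \tag{19}$$
By (17) and (19), the inequality $a\ge\kappa/2$ propagates from $s$ to $s+1$ when $j$ is large.

Now suppose that $a(s_j')=0$, which imposes two linear conditions on $\xi$. Then $a<\kappa/2$ at all times $s_j+i\le s_j'$ with $i$ a nonnegative integer. So (19) gives geometric decay of $\kappa$. This proves (16).

Pass to a subsequence and apply rotations of $\mathbb R^m$ tending to the identity, so that $\Lambda_j=\Lambda$ is fixed. Increase $s_j$ by an amount tending slowly to infinity. Then (16) still holds, and its left side is $o(1)$. We may therefore take every $Z_s$ in $\mathcal T_\Lambda$, the set of profiles in $\mathcal T$ with values in $\Lambda$.

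### Step 2. The best mirror

A *mirror* $\mu$ consists of an affine hyperplane $\{y\cdot\nu=c\}$ and a reflection $S=I-2\xi\otimes\xi$, where $\xi\in\Lambda$ is a unit vector. Mirrors form a manifold of dimension $n+1$. They act as involutions by
$$(\mu U)(y)=S\,U\big(y-2(y\cdot\nu-c)\nu\big).$$

Each $Y\in\mathcal T_\Lambda$ is fixed by the mirror $\mu_Y$ whose hyperplane is the interface of $Y$ and whose reflection exchanges $e_+$ and $e_-$. Since $\dim\Lambda=2$, this mirror is uniquely defined and depends continuously on $Y$, even when $e_+=e_-$.

Take coordinates with $y\cdot\nu=y_1$, and let $\hat e\in\Lambda$ be a unit vector orthogonal to $e_+$. On $\{y_1>0\}$, the derivatives of $\mu\mapsto\mu Y$ at $\mu_Y$ span
$$y_1e_+,\qquad y_1y_le_+\ \ (2\le l\le n),\qquad y_1^2\hat e . \tag{20}$$
Differentiating $\mu\mu Y=Y$ shows that these derivatives are odd under $\mu_Y$.

The $n+1$ fields in (20) are independent. Also $\partial_\mu(\mu U)\in L^2$ is jointly continuous in $\mu$ and $U\in\mathcal K$. By compactness, there is $\delta>0$ such that
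$$\operatorname{dist}(\mu,\mu')\le C\|\mu U-\mu'U\| \tag{21}$$
whenever $Y\in\mathcal T_\Lambda$, $U\in\mathcal K$, $\|U-Y\|\le\delta$, and $\mu,\mu'$ lie within $\delta$ of $\mu_Y$.

Let $\alpha(s)$ be the minimum of $\|U(s)-\mu U(s)\|$ over mirrors within $\delta$ of $\mu_{Z_s}$, and let $\mu(s)$ be a minimizer. By (21), $\mu(s)$ is $o(1)$-close to $\mu_{Z_s}$, so the minimum is interior. Locally in $s$, it can be taken over a fixed compact set of mirrors. Hence $\alpha$ is continuous.

### Step 3. Coercivity

We use the continuous function
$$\beta_0(z,\tilde z)=2\,\frac{|z-\tilde z|^2-(|z|-|\tilde z|)^2}{|z|+|\tilde z|},\qquad\beta_0(0,0)=0 .$$
It satisfies $0\le\beta_0\le\beta$, by (4) and $4|z||\tilde z|\le(|z|+|\tilde z|)^2$.

Put $\tilde U=\mu(s)U(s)$ and $D=U(s)-\tilde U$. We claim that there are $\sigma_2,C>0$ such that, for large $j$,
$$\mathcal Q(D)+\int\beta_0(U,\tilde U)\ge\sigma_2\|D\|^2-C\|\operatorname{pr}_{\Lambda^\perp}D\|^2. \tag{22}$$

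Suppose not. Then there is a sequence of indices $j\to\infty$ and times, labelled by $i$, along which
$$\|\nabla D\|^2+\int\beta_0+i\|\operatorname{pr}_{\Lambda^\perp}D\|^2<(2+1/i)\|D\|^2. \tag{23}$$
Along a subsequence, $U$ and $\tilde U$ converge in $C^1_{\rm loc}$ to some $Y\in\mathcal T_\Lambda$, and $D/\|D\|$ converges weakly in $H^1$ to some $w$.

The limit has $\|w\|=1$, takes values in $\Lambda$, and is odd under $\mu_Y$. Minimality of $\mu(s)$ gives $D\perp\partial_\mu(\mu U)$. By oddness, $w$ is therefore orthogonal on $\{y_1>0\}$ to the fields (20).

Let $\perp$ denote the component orthogonal to $Y$. Locally away from the interface, $\beta_0=|D^\perp|^2/|Y|+o(|D|^2)$. Hence
$$\mathcal Q(w)+\int\frac{|w^\perp|^2}{|Y|}\le0. \tag{24}$$

*The trace of $w$ on $\{y_1=0\}$ vanishes.* Put
$$\psi=|U|-|\tilde U|,\qquad\Xi=(|D|-2|\psi|)_+^2 .$$
On the hyperplane of $\mu(s)$ we have $\psi=0$, so $\Xi=|D|^2$ there. On $\{\Xi>0\}$, both $U$ and $\tilde U$ are nonzero, and
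$$\frac{|D|^2}{|U|+|\tilde U|}\le\beta_0,\qquad|\nabla\psi|\le|\nabla D|+|f(U)-f(\tilde U)||\nabla U|\le|\nabla D|+\frac{4|D||\nabla U|}{|U|+|\tilde U|}.$$

Fix $R$ and a small $\varepsilon$. In $B_{R+1}$, within distance $\varepsilon$ of the hyperplane, we eventually have $|U|+|\tilde U|\le2\varepsilon^2$ and $|\nabla U|\le2\varepsilon$. In this slab the preceding inequalities give
$$\varepsilon^{-1}\Xi+|\nabla\Xi|\le C\varepsilon\big(|\nabla D|^2+\beta_0\big).$$
Integrate along normal segments of length $\varepsilon$ and use (23). The surface integral of $|D|^2$ over the part of the hyperplane in $B_R$ is then at most $C_R\varepsilon\|D\|^2$.

After rigid motions tending to the identity, the hyperplane is $\{y_1=0\}$. The trace is weakly continuous, and $\varepsilon$ and $R$ are arbitrary. So $w$ has zero trace.

By oddness, the two half-spaces contribute equally to (24). On $\{y_1>0\}$ write $w=w^1e_++w^2\hat e$. By (20), the odd extension of $w^1$ is orthogonal to all polynomials of degree at most two. So its contribution to (24) is positive unless $w^1=0$. By (13) and (20), the same holds for $w^2$. Hence $w=0$, a contradiction. This proves (22).

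### Step 4. The mirror converges

Fix $s$, and let $\mu^\tau$ be $\mu(s)$ with $c$ replaced by $e^\tau c$. This is a fixed mirror in the original variables. So for $0\le\tau\le1$, the map $\tilde U_\tau=\mu^\tau U(s+\tau)$ solves the equation in (7) with forcing of norm at most $Ce^{-2s}$.

For $D_\tau=U(s+\tau)-\tilde U_\tau$ we obtain
$$\tfrac12\tfrac d{d\tau}\|D_\tau\|^2\le-\mathcal Q(D_\tau)-\int\beta_0\big(U(s+\tau),\tilde U_\tau\big)+Ce^{-2s}\|D_\tau\|. \tag{25}$$
The right side is continuous in $\tau$. Also $\alpha(s+\tau)\le\|D_\tau\|$, with equality at $\tau=0$.

A change of variables and the Cauchy–Schwarz inequality give $\|\mu\Phi\|^2\le C\|\Phi\|$ for $\Phi\in\mathcal K$ and $|c|\le1$. So (16) yields $\|\operatorname{pr}_{\Lambda^\perp}D\|^2\le Ce^{-\sigma_1(s-s_j)}$.

By (22) and (25), the upper right derivative of $\alpha^2$ is at most
$$-2\sigma_2\alpha^2+Ce^{-\sigma_1(s-s_j)}+Ce^{-2s}.$$
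Hence $\alpha(s)\le Ce^{-\sigma_3(s-s_j)}$ for some $\sigma_3\in(0,1)$.

Gronwall's inequality in (25) gives the same bound for $\|D_\tau\|$ when $0\le\tau\le1$. By (21),
$$\operatorname{dist}\big(\mu^\tau,\mu(s+\tau)\big)\le Ce^{-\sigma_3(s-s_j)} .$$
Summing over unit steps, the pair $(\nu\otimes\nu,S)$ of $\mu(s)$ changes by at most $Ce^{-\sigma_3T}$ between $s_j+T$ and $s_j'$.

For fixed $T$ we have $\mu(s_j+T)\to\mu_Z$ and $\mu(s_j')\to\mu_{Z'}$. Letting $T\to\infty$ gives $\mu_Z=\mu_{Z'}$, which is the assertion. ∎

## 7. Proof of Theorem 2

One more lemma controls the direction of $u$.

**Lemma 7.1.** *For each $\varepsilon\in(0,\frac12)$ there is $\delta>0$ with the following property. Let $u$ be a solution near $\overline{Q_1^-}$ and let $|\xi|=1$. If $|u|\le\delta$ on $Q_1^-\cap\{\xi\cdot u<2\varepsilon|u|\}$, then $\xi\cdot u\ge\varepsilon|u|$ in $Q_{1/2}^-$.*

*Proof.* We use a De Giorgi-type iteration. Put
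$$r_i=\tfrac12(1+2^{-i}),\qquad\psi_i=\varepsilon(1+2^{-i})|u|-\xi\cdot u,\qquad m_i=\sup_{Q_{r_i}^-\cap\{\psi_i>0\}}|u| .$$
If one of these sets is empty, we are done.

Where $u\ne0$, it is smooth and $(\Delta-\partial_t)|u|\ge1$. So on $Q^-_{r_i}\cap\{\psi_i>0\}$,
$$(\Delta-\partial_t)\psi_i\ge\psi_i/|u|\ge\psi_i/m_i,\qquad\psi_i\le2m_i .$$
Let $\tau=r_i-r_{i+1}$ and $(x_1,t_1)\in Q^-_{r_{i+1}}$. In $Q^-_\tau(x_1,t_1)$, the positive function
$$v=2m_i\tau^{-2}\big(|x-x_1|^2+t_1-t+(2n+1)m_i\big)$$
satisfies $(\Delta-\partial_t)v\le v/m_i$. It dominates $\psi_i$ on the parabolic boundary. The maximum principle gives $\psi_i(x_1,t_1)\le C4^im_i^2$.

Where $\psi_{i+1}>0$, we have $\psi_i\ge\varepsilon2^{-i-1}|u|$. Hence $m_{i+1}\le C\varepsilon^{-1}8^im_i^2$, and $m_i\to0$ if $\delta$ is small. A point of $Q_{1/2}^-$ with $\xi\cdot u<\varepsilon|u|$ would satisfy $0<|u|\le m_i$ for all $i$, which is impossible. ∎

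### The modulus converges uniformly

We claim that (S) always implies $|Z'|=|Z|$. By Corollary 5.3, only the case $Z\in\mathcal T$ remains. It suffices to verify the hypothesis of Proposition 6.1.

Suppose it fails. Along a subsequence, $\operatorname{dist}(U_j(s),\mathcal T)$ reaches some $\varepsilon_0>0$. For $0<\varepsilon\le\varepsilon_0$, let $s_j(\varepsilon)$ be the first time after $s_j$ at which this distance equals $\varepsilon$. Fix a subsequence with $U_j(s_j(\varepsilon_0))\to Y$. For each $\varepsilon$, a further subsequence gives $U_j(s_j(\varepsilon))\to Y_\varepsilon$.

These limits have energy $\frac12$ and lie outside $\mathcal T$, so they are of type (P\*). Corollary 5.3 gives $|Y_\varepsilon|=|Y|$. Letting $\varepsilon\to0$ yields $|Y|=\frac12(y\cdot\nu)^2$ for some $\nu$. Then $Y\in\mathcal T$, a contradiction.

By compactness of $\mathcal K$, the claim means that
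$$|U_X(s)|\text{ converges as }s\to\infty,\text{ uniformly for }X\in K. \tag{26}$$

### Proof of (a)

Take $K=\{X\}$. If $\Theta(X)\ne\frac12$, Corollary 5.3 gives uniqueness. Suppose $\Theta(X)=\frac12$. The limit points of $U_X(s)$ form a connected set of profiles, all with the same modulus.

For a limit profile $Z$, let $\mathcal C(Z)$ be the convex cone generated by its values. It is a ray, a planar sector of angle less than $\pi$, or a line. We show that it does not depend on $Z$.

Suppose some $\mathcal C(Z)$ is not a line. Let $\xi$ be a unit vector that is strictly positive on $\mathcal C(Z)\setminus\{0\}$. The corresponding blow-up $u_0$ satisfies $\xi\cdot u_0\ge3\varepsilon|u_0|$ for some $\varepsilon>0$. On the set $\{\xi\cdot u_{X,r}<2\varepsilon|u_{X,r}|\}$ we then have
$$\varepsilon|u_{X,r}|\le C|u_{X,r}-u_0| .$$
So Lemma 7.1 applies to $u_{X,r}$ for a suitable $r$. Hence $\xi\cdot Z'\ge0$ for every limit profile $Z'$. By duality, $\mathcal C(Z')\subset\mathcal C(Z)$. In particular $\mathcal C(Z')$ is not a line, and exchanging the roles gives equality.

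Suppose instead that every $\mathcal C(Z)$ is a line. Then all limit profiles lie in $\mathcal T$ and have $e_-=-e_+$. By Proposition 6.1, any two of these lines are the $(-1)$-eigenspace of the same reflection, so they coincide.

The modulus and the cone determine $Z$ up to exchanging $e_+$ and $e_-$. So the limit set has at most two points. It is connected, hence a single point. Lemma 4.1(ii) now gives (a).

### Proof of (b)

Let $X\in\rm Reg$. By (11), $u_{X,r}$ vanishes on any given compact subset of $\{x\cdot\nu<0,\ t\le0\}$ when $r$ is small. So the density is positive.

At the other points of $\Gamma_0$, the blow-up is nonzero almost everywhere, so the density is zero. Near a point of $\Gamma\setminus\Gamma_0$, the set $\{u=0\}$ has measure zero.

### Proof of (c)

We have $\Sigma_k=\{\Theta=\frac k{k+1}\}$. Upper semicontinuity shows that $\bigcup_{l\ge k}\Sigma_l$ is closed. Consequently each point of $\Sigma_k$ has a compact relative neighbourhood $K\subset\Sigma_k$.

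For types (T), (P) and (V$_k$), the modulus $|u_X|$ is a polynomial $\frac12x\cdot A_Xx-b_Xt$ with $A_X\ge0$ and $b_X\ge0$. For fixed $s$, the map $X\mapsto U_X(s)$ is continuous. So (26) gives continuity of the coefficients on $K$. Together with Lemma 4.1(ii), it also gives the uniform expansion.

### Proof of (d)

Let $F$ be a compact relative neighbourhood of $x_0$ in the slice $\Sigma_k\cap\{t=t_0\}$, and write $A_x=A_{(x,t_0)}$. Since $u$ vanishes on $F$ and $A_x\ge0$, part (c) gives
$$|A_x(x'-x)|=o(|x'-x|)\quad\text{uniformly for }x,x'\in F .$$
As in [C], Whitney's extension theorem yields $\Psi\in C^1(\mathbb R^n;\mathbb R^n)$ with $\Psi=0$ and $D\Psi=A_x$ on $F$. Compose $\Psi$ with the projection onto the range of $A_X$. By the implicit function theorem, the zero set of this map near $x_0$ is the required submanifold.

For the dimension bound, take $(x,t),(x',t')\in\Sigma_k$ near $X$ and apply (c) at the later of the two points. For any $\varepsilon>0$, in a small enough neighbourhood,
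$$\tfrac12(x-x')\cdot A_X(x-x')+b_X|t-t'|\le\varepsilon\big(|x-x'|^2+|t-t'|\big).$$
So near $X$, the orthogonal projection of $\Sigma_k$ into the subspace $\{A_Xx=0,\ b_Xt=0\}$ is bi-Lipschitz for the parabolic metric. By Theorem 1, this subspace has parabolic dimension at most $n+2-k$. ∎

## References

[AFSW] G. Aleksanyan, M. Fotouhi, H. Shahgholian, G. S. Weiss, *Regularity of the free boundary for a parabolic cooperative system*, Calc. Var. Partial Differential Equations 61 (2022).

[ALS] J. Andersson, E. Lindgren, H. Shahgholian, *Optimal regularity for the no-sign obstacle problem*, Comm. Pure Appl. Math. 66 (2013); parabolic case, arXiv:1210.2849.

[ASUW] J. Andersson, H. Shahgholian, N. Uraltseva, G. S. Weiss, *Equilibrium points of a singular cooperative system with free boundary*, Adv. Math. 280 (2015).

[BC] S. Brendle, K. Choi, *Uniqueness of convex ancient solutions to mean curvature flow in $\mathbb R^3$*, Invent. Math. 217 (2019).

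[C] L. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[CPS] L. Caffarelli, A. Petrosyan, H. Shahgholian, *Regularity of a free boundary in parabolic potential theory*, J. Amer. Math. Soc. 17 (2004).

[CSV] M. Colombo, L. Spolaor, B. Velichkov, *A logarithmic epiperimetric inequality for the obstacle problem*, Geom. Funct. Anal. 28 (2018).

[DTW] L. Du, X. Tang, C. Wang, *Optimal regularity of solutions to a singular cooperative system*, arXiv:2609.13604.

[FK] M. Fotouhi, H. Koch, *Higher regularity of the free boundary in a semilinear system*, Math. Ann. 388 (2024).

[LM] E. Lindgren, R. Monneau, *Pointwise regularity of the free boundary for the parabolic obstacle problem*, arXiv:1305.7349.

[M] R. Monneau, *On the number of singularities for the obstacle problem in two dimensions*, J. Geom. Anal. 13 (2003).

[S] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

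[SUW1] H. Shahgholian, N. Uraltseva, G. S. Weiss, *The two-phase membrane problem: regularity of the free boundaries in higher dimensions*, Int. Math. Res. Not. (2007).

[SUW2] H. Shahgholian, N. Uraltseva, G. S. Weiss, *The parabolic two-phase membrane problem: regularity in higher dimensions*, arXiv:0712.3411.

[SW] H. Shahgholian, G. S. Weiss, *The two-phase membrane problem: an intersection-comparison approach to the regularity at branch points*, arXiv:math/0502015.

[W] G. S. Weiss, *Self-similar blow-up and Hausdorff dimension estimates for a class of parabolic free boundary problems*, SIAM J. Math. Anal. 30 (1999).
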